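\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\title[Critical window for SOS level lines]{Critical window and logistic law for the number of SOS level lines above a wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\begin{abstract}
We study the low-temperature $(2+1)$D SOS model above a hard wall in an $L\times L$ box, whose macroscopic level lines are modelled by line ensembles with geometric area tilts. Caputo, Lubetzky, Martinelli, Sly, and Toninelli (2016) found the number of these lines except near a sequence of critical side lengths, at each of which a new line appears. They left the critical window as an open problem. The best bound on its width in this class of models has been $L^{1/2+o(1)}$, due to Chen and Lubetzky (2026). We prove that the window has bounded width and we compute its profile. There are real numbers $L_h$ such that the $h$th line is present with probability $1/(1+e^{-w(L-L_h)})+o(1)$, where $w$ is twice the square root of the area of the Wulff shape. This gives the asymptotic law of the number of lines with no exceptional side lengths. The proof uses reflection positivity to differentiate, in the side length, free energy estimates that are accurate only to $o(L)$.
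\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

The $(2+1)$D solid-on-solid (SOS) model is the standard height function approximation of a low-temperature 3D Ising interface. On an $L\times L$ box with zero boundary values, a hard wall at height zero pushes the surface up to a height of order $\log L$ \cite{BEF}. Caputo, Lubetzky, Martinelli, Sly, and Toninelli \cite{CLMST14,CLMST} showed that the surface is then a stack of nested plateaus, each bounded by one macroscopic level line. At inverse temperature $\beta$, the line at height $k$ is rewarded for the area it encloses at a rate proportional to $e^{-4\beta k}$.

This description is the origin of line ensembles with geometric area tilts. Their Brownian version was introduced in \cite{CIW19,CIW2} and studied further in \cite{DLZ,CG,GW}. Serio \cite{Ser} proved that random walk ensembles converge to it when the length of the walks diverges before their number does, and Hegde, Kim, and Serio \cite{HKS} allowed the two to diverge together. For the fluctuations of the level lines of the surface itself, see \cite{CKL} and the recent preprint \cite{scaling}.

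These effective models take as given the number of curves, which in turn fixes the tilt of the top curve. For most $L$ this number was determined in \cite{CLMST}. It jumps from $h-1$ to $h$ when $L$ passes a critical value of roughly $4\beta e^{4\beta h}$, and side lengths within a factor $1+o(1)$ of that value were excluded. The critical window and the behavior inside it were posed there as an open problem (see the discussion after \cite[Theorem 2]{CLMST}). Chen and Lubetzky \cite{CL} recently bounded the width of the window by $L^{1/2+o(1)}$ for the Discrete Gaussian and related $|\nabla\phi|^p$ models, and extended the SOS shape theorem to critical side lengths. We know of no better bound in any of these models.

The appearance of a line is a first-order transition. For periodic or weak boundary conditions, the rounding of such transitions was computed by Borgs and Koteck\'y \cite{BK1,BK2}, who evaluate the partition function of each phase with relative error $o(1)$. That is out of reach here, because each phase contains of order $\log L$ interacting lines. One expects the log-odds of the two phases to contain, among other corrections, a term of order $L^{1/3}$ given by the free energy of the area-tilted ensemble. The closest classical analogue is the 2D Ising model with minus boundary conditions in a field of order $1/L$ \cite{SS,KM}.

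In this paper we show that the window has width $O(1)$, and that the law of the number of lines inside it is logistic. We never evaluate the corrections. Instead we detect each phase by a pair of mirror-image events near the two ends of a rectangle. Reflection positivity \cite{FILS} then makes the partition function of each phase separately log-convex in the length of the rectangle. For a convex function, an affine approximation with error $o(L)$ on an interval of length of order $L$ determines the increments with error $o(1)$; this is the mechanism of Griffiths' lemma. So it is enough to prove estimates of surface order, and we compare two independent surfaces so that the lower lines cancel.

\subsection{Definitions}

Throughout, $\beta$ is fixed and sufficiently large. We write $C$ for absolute constants, and $\delta$ for constants that depend only on $\beta$ and tend to $0$ as $\beta\to\infty$. Both may change from line to line. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on $\beta$. Distances are in the sup norm unless stated otherwise.

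Let $R=\{1,\dots,a\}\times\{1,\dots,b\}$. A configuration is a function $\phi:\Z^2\to\Z_{\ge0}$ vanishing outside $R$, and its weight is $\exp(-\beta\sum_{x\sim y}|\phi_x-\phi_y|)$, the sum being over nearest-neighbor edges. We write $Z_{a,b}(E)$ for the total weight of an event $E$, $\pi_{a,b}$ for the normalized measure, and $\pi_L=\pi_{L,L}$. Let $\hat\pi$ be the infinite-volume measure with zero boundary values and no wall. With or without the wall, the model satisfies the FKG inequality and is stochastically increasing in its boundary values.

To define level lines, add the north-east diagonals to $\Z^2$, obtaining a triangular lattice. A \emph{contour} is an oriented self-avoiding path in the dual hexagonal lattice, and a \emph{loop} is an oriented simple cycle there. This is the splitting rule of \cite{CLMST}. Each edge of a contour separates a \emph{left site} from a \emph{right site}. The length $|\omega|$ of a contour $\omega$ is the number of nearest-neighbor edges it crosses. There are at most $C^n$ contours of length $n\ge1$ from a given vertex. The set $\Int\gamma$ of sites enclosed by a loop satisfies $|\Int\gamma|\le|\gamma|^2/16$.

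A loop is \emph{up} if its left sites are inside it, and \emph{down} otherwise. It is a \emph{$k$-loop} of $\phi$ if $\phi\ge k$ on its left sites and $\phi<k$ on its right sites. We call a loop \emph{big} if it encloses more than half of the sites of $R$. The number of macroscopic level lines is
\[
\nn=\max\{k:\phi\text{ has a big up $k$-loop}\},
\]
with $\nn=0$ if there is none. For $h\ge1$, the event $\{\nn\ge h\}$ is increasing, and it holds exactly when there is a big up $h$-loop.

Next we recall the surface tension. For a set $\omega$ of oriented edges, let $E(\omega)$ be the event that no down loop of the surface encloses a left site of $\omega$, and no up loop encloses a right site. The usual weight of an SOS contour is
\[
q(\omega)=e^{-\beta|\omega|}\,\hat\pi(E(\omega)).
\]
Let $Q(x)$ be the sum of $q$ over all contours from the unit square at $0$ to the unit square at $x\in\Z^2$. We use the following result of Dobrushin, Koteck\'y, and Shlosman \cite[Chapter 4]{DKS}; see also \cite[Section 2]{IST}, and \cite[Section 2]{CKL} for the SOS case. There is a norm $\tau$ with the symmetries of $\Z^2$ such that
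\begin{equation}\label{dks}
\log Q(x)=-\tau(x)+o(|x|)\qquad\text{as }|x|\to\infty .
\end{equation}
For each $\xi>0$, this remains true if the sum is restricted to contours within distance $\xi|x|$ of the segment $[0,x]$. Moreover $(\beta-C)|x|_1\le\tau(x)\le(\beta+\delta)|x|_1$. Let $W$ be the Wulff shape, the convex body with support function $\tau$, and put
\[
\tau_0=\tau(1,0),\qquad \lambda_*=2\tau_0+\sqrt{|W|},\qquad w=2\sqrt{|W|}.
\]
Both $\lambda_*$ and $w$ differ from $4\beta$ by at most $C$.

Finally we state what we need from \cite{CLMST}. By Lemma 2.4 there, the limit $c_\infty=\lim_k e^{4\beta k}\hat\pi(\phi_0\ge k)$ exists, and $|c_\infty-1|\le\delta$. Define
\[
\rho_k=c_\infty e^{-4\beta k},\qquad \eps_k=\rho_k-\rho_{k+1},\qquad H(L)=\Big\lfloor\frac{\log L}{4\beta}\Big\rfloor,\qquad \lambda(L)=\eps_{H(L)}L .
\]
There is a constant $\lambda_c$, with $|\lambda_c/4\beta-1|\le\delta$, such that the following hold with $\pi_L$-probability tending to one.
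\begin{enumerate}
\item[(K1)] $\nn\le H(L)$ and $\max\phi\le\log L$ \cite[Theorem 2(a), Corollary 1.2]{CLMST}.
\item[(K2)] If $\lambda(L)\to\lambda$, then $\nn=H(L)$ when $\lambda>\lambda_c$, and $\nn=H(L)-1$ when $\lambda<\lambda_c$ \cite[Theorem 2(b)]{CLMST}.
\item[(K3)] If $\lambda(L)\to\lambda>\lambda_c$, then some up $H(L)$-loop encloses the \emph{cross} formed by the sites within $\theta L$ of a middle line of the box and at distance at least $\sqrt L$ from its boundary. Here $\theta>0$ depends on $\beta$ and $\lambda$ \cite[Theorems 2 and 3]{CLMST}.
\end{enumerate}

\subsection{Main results}

Our first result gives the law of $\nn$ for all large $L$.

\begin{theorem}\label{main}
Let $\beta$ be sufficiently large. There are real numbers $L_h$ with $\eps_hL_h\to\lambda_c$ such that, as $L\to\infty$ and with $H=H(L)$,
\[
\pi_L(\nn=H)=\frac1{1+e^{-w(L-L_H)}}+o(1),\qquad
\pi_L(\nn=H-1)=\frac1{1+e^{w(L-L_H)}}+o(1).
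\]
\end{theorem}

This follows from a sharp estimate of the effect of adding one column to a rectangle, which remains valid when one of the two phases is exponentially unlikely. From now on $h\to\infty$, and we write
\[
\eps=\eps_h,\qquad N=4\beta/\eps,\qquad L_*=\lambda_*/\eps,\qquad A=\{\nn\ge h\},\qquad s(a,b)=\log\frac{Z_{a,b}(A)}{Z_{a,b}(A^c)} .
\]
Let $\eta=10^{-7}$, and let $I_t$ be the set of integers within $tN$ of $L_*$. Note that $I_{2\eta}\subset[0.99N,1.01N]$.

\begin{theorem}\label{column}
Uniformly in $a,b\in I_\eta$,
\[
s(a+1,b)-s(a,b)=\eps b-2\tau_0+o(1).
\]
\end{theorem}

\begin{remark}
By Theorem \ref{main}, $\nn$ concentrates on one value along a sequence of boxes if and only if $|L-L_{H(L)}|\to\infty$. The two-point concentration of \cite{CLMST} cannot be improved: at the integer nearest to $L_h$, both values have probability at least $(1+e^{w/2})^{-1}-o(1)$.
\end{remark}

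\begin{remark}
In the effective model of \cite{CIW19,Ser}, the $i$th curve from the top has tilt $\mathfrak a\mathfrak b^{i-1}/L$, where $\mathfrak b=e^{4\beta}$ and $\mathfrak a=\eps_{\nn}L$. Inside the window $\mathfrak a$ is random, and is close to $\lambda_c$ or to $\mathfrak b\lambda_c$. Thus the candidate for the local scaling limit at criticality is a mixture of two area-tilted ensembles, with the weights in Theorem \ref{main}. We do not prove that convergence here.
\end{remark}

\begin{remark}
The number $L_h$ is defined as the point at which the interpolated log-odds vanish, and we locate it only to first order. We also treat only the SOS model. Lemma \ref{convex} below holds for $|\nabla\phi|^p$ whenever $1\le p\le2$, but Section \ref{surface} uses that the SOS energy is additive over level lines.
\end{remark}

Both theorems are deduced in Section \ref{logistic} from the following coarser estimates, which we prove in Section \ref{surface}. Define
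\[
\Delta(a,b)=\eps^{-1}\big[(\eps a-2\tau_0)(\eps b-2\tau_0)-|W|\big].
\]

\begin{theorem}\label{coarse}
Uniformly in $a,b\in I_{2\eta}$, we have $\pi_{a,b}(\nn\ge h-1)\to1$ and
\begin{equation}\label{odds}
s(a,b)=\Delta(a,b)+o(N).
\end{equation}
With $m=\lfloor\eta N\rfloor$, uniformly in $a,b\in I_\eta$,
\begin{equation}\label{affine}
Z_{a+m,b}(A^c)\,Z_{a-m,b}(A^c)\le e^{o(N)}Z_{a,b}(A^c)^2 .
\end{equation}
\end{theorem}

The function $\Delta$ is the value of the variational problem of \cite{SS,CLMST}. Estimate \eqref{odds} is in the spirit of those papers and of \cite{CL}, but we need it for rectangles and on the exponential scale, so we prove it in full.

\section{Proof of the logistic law}\label{logistic}

\subsection{Preliminaries}

We use the representation of the surface without a wall as a gas of loops \cite{DM,Lac}. Two loops are \emph{compatible} if their interiors are nested or disjoint and they never traverse an edge in opposite directions. Collecting the $k$-loops over all $k$ gives a bijection between finitely supported functions $\psi:\Z^2\to\Z$ and finite multisets $M$ of pairwise compatible loops. The inverse is $\psi=\sum_{\gamma\in M}\pm\mathbf 1_{\Int\gamma}$, with the plus sign for up loops, and
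\[
\sum_{x\sim y}|\psi_x-\psi_y|=|M|:=\sum_{\gamma\in M}|\gamma| .
\]
For a finite family $\cA$ of loops, let $\nu_\cA$ be the law on compatible multisets from $\cA$ with weights $e^{-\beta|M|}$. Removing loops preserves compatibility, so
\begin{equation}\label{peierls}
\nu_\cA(\text{all loops of $M$ occur, with their multiplicities})\le e^{-\beta|M|}.
\end{equation}

If $\psi_x\le-k$, then at least $k$ down loops enclose $x$. One down loop around $x$ has length $4$, and the others have total weight at most $Ce^{-6\beta}$. A loop enclosing two sites has length at least $6$. Summing \eqref{peierls} therefore gives, for $k\ge1$ and $x\ne y$,
\begin{equation}\label{tails}
\begin{split}
\nu_\cA(\psi_x\le-k)&\le\sum_{j\le k}e^{-4\beta(k-j)}(Ce^{-6\beta})^j\le(1+\delta)e^{-4\beta k},\\
\nu_\cA(\psi_x\le-k,\ \psi_y\le-k)&\le\sum_{j\le k}(2e^{-4\beta})^{2(k-j)}(Ce^{-6\beta})^j\le e^{-5\beta k}.
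\end{split}
\end{equation}
The same bounds hold for $-\psi$.

The first lemma shows that the phase can be read off near either end of the rectangle. Let $T=([0.05N,0.35N]\times[0.05N,0.95N])\cap\Z^2$. Let $U$ be the event that $T$ contains a nearest-neighbor path of diameter at least $N/1000$ on which $\phi\ge h$. Let $T'$ and $U'$ be the images of $T$ and $U$ under the reflection $x_1\mapsto a+1-x_1$. Put $B=U^c\cap U'^c$ and $\kappa=10^{-5}\beta$.

\begin{lemma}\label{test}
For large $h$ and $a,b\in I_{2\eta}$, the events $A\triangle U$ and $A\triangle U'$ have $\pi_{a,b}$-probability at most $e^{-2\kappa N}$.
\end{lemma}

\begin{proof}
We begin with a bound of the type of \cite[Proposition 2.7]{CLMST}. Let $\gamma$ be an up loop with interior $S$. Condition on $\gamma$ being an $h$-loop and on $\phi$ outside $S$. The law on $S$ is then the no-wall measure with boundary value $h$, conditioned on an increasing event. By FKG and \eqref{tails}, it gives probability at least $e^{-(1+\delta)\eps|S|}$ to $\{\phi\ge1\text{ on }S\}$. On this event we may lower $\phi$ by one on $S$, which multiplies the weight by $e^{\beta|\gamma|}$. Hence
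\begin{equation}\label{crude}
\pi_{a,b}(\gamma\text{ is an $h$-loop})\le\exp\big(-\beta|\gamma|+(1+\delta)\eps|S|\big).
\end{equation}

Call $\gamma$ \emph{giant} if $|S|\ge0.94N^2$ and $|\gamma|\le4.2N$. If $|S|<0.94N^2$, then $|S|\le0.97N|\gamma|/4$. If $|\gamma|>4.2N$, we use $|S|\le1.0201N^2$. In both cases the exponent in \eqref{crude} is at most $-0.02\beta|\gamma|$. So, outside an event of probability $e^{-3\kappa N}$, every up $h$-loop of length at least $N/500$ is giant. In that case $U$ implies $A$, and $A$ implies that there is a giant $h$-loop.

Suppose that $\gamma$ is a giant $h$-loop and $U$ fails. Tile all but $0.01N^2$ of the $0.27N^2$ sites of $T$ by squares of side $\lceil N/1000\rceil+1$. The tiles met by $\gamma$ have total area at most $0.05N^2$, and those outside $\gamma$ have total area at most $0.09N^2$. So some tile lies inside $\gamma$. Since $U$ fails, this tile is crossed by a $*$-connected path on which $\phi<h$, where $*$-connectivity allows both diagonals.

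Let $S'$ be the $*$-component of $\{x\in\Int\gamma:\phi_x<h\}$ containing this path, with its holes filled. The component contains no left site of $\gamma$, so $\phi$ increases strictly along every nearest-neighbor edge leaving $S'$. The duals of these edges form a connected set, of size $n\ge N/500$. Raising $\phi$ by one on $S'$ shows that a given $S'$ has this property with probability at most $e^{-\beta n}$. The sum over $S'$ is at most $e^{-3\kappa N}$. The argument for $U'$ is identical.
\end{proof}

The second lemma is the only place where reflection positivity is used.

\begin{lemma}\label{convex}
Fix $h$ and $b\in I_{2\eta}$. The functions
\[
g_+(a)=\log Z_{a,b}(U\cap U'),\qquad g_-(a)=\log Z_{a,b}(B)
\]
are convex on the integers $a\ge0.8N$.
\end{lemma}

\begin{proof}
For a column $\xi\in\Z_{\ge0}^b$, let $V(\xi)=\sum_{y=0}^b|\xi_{y+1}-\xi_y|$, where $\xi_0=\xi_{b+1}=0$. The kernel
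\[
\mathsf T(\xi,\xi')=e^{-\beta V(\xi)/2}\prod_{y=1}^b e^{-\beta|\xi_y-\xi'_y|}\;e^{-\beta V(\xi')/2}
\]
defines a bounded symmetric operator on $\ell^2(\Z_{\ge0}^b)$. It is positive semidefinite because $n\mapsto e^{-\beta|n|}$ has a positive Fourier transform.

Let $k=\lceil0.35N\rceil$. Let $u(\xi)$ be $e^{\beta V(\xi)/2}$ times the total weight of the configurations on the first $k$ columns that satisfy $U$ and have last column $\xi$. In this weight we omit the edges to column $k+1$. The vector $u$ does not depend on $a$, and $\|u\|^2$ is at most the partition function of a $(2k-1)\times b$ rectangle. Since $U'$ is the mirror image of $U$,
\[
Z_{a,b}(U\cap U')=\langle u,\mathsf T^{a+1-2k}u\rangle=\int_{[0,\infty)}t^{a+1-2k}\,d\mu_u(t),
\]
where $\mu_u$ is the spectral measure of $u$. This is log-convex in $a$ by the Cauchy--Schwarz inequality. For $g_-$, replace $U$ by $U^c$.
\end{proof}

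\subsection{Proof of Theorems \ref{main} and \ref{column}}

We have $\Delta(L_*,L_*)=0$, and both partial derivatives of $\Delta$ lie in $[\beta,3\beta]$ on the range under consideration. Thus
\begin{equation}\label{smallD}
|\Delta(a,b)|\le\kappa N/2\qquad\text{for }a,b\in I_{2\eta}.
\end{equation}
By \eqref{odds}, both $A$ and $A^c$ have probability at least $e^{-\kappa N}$. Lemma \ref{test} then gives
\begin{equation}\label{gpm}
g_+(a)=\log Z_{a,b}(A)+o(1),\qquad g_-(a)=\log Z_{a,b}(A^c)+o(1).
\end{equation}

Let $a,b\in I_\eta$. By Lemma \ref{convex},
\begin{equation}\label{sandwich}
\frac{g_\pm(a)-g_\pm(a-m)}m\le g_\pm(a+1)-g_\pm(a)\le\frac{g_\pm(a+m)-g_\pm(a)}m .
\end{equation}
For $g_-$, the two outer terms differ by $o(1)$, by \eqref{affine} and \eqref{gpm}. The same is true for $g_+$, because $g_+=g_-+\Delta(\cdot,b)+o(N)$ and $\Delta(\cdot,b)$ is affine. So in both cases the middle term of \eqref{sandwich} equals the right term up to $o(1)$. Subtracting and using \eqref{gpm}, we get
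\[
s(a+1,b)-s(a,b)=\frac{\Delta(a+m,b)-\Delta(a,b)+o(N)}m+o(1)=\eps b-2\tau_0+o(1).
\]
This proves Theorem \ref{column}.

We turn to Theorem \ref{main}. Let $\lambda\ne\lambda_*$ be close to $\lambda_*$, and take $L=\lfloor\lambda/\eps\rfloor$. Then $H(L)=h$, and by \eqref{odds} the probability of $A$ tends to $1$ if $\lambda>\lambda_*$ and to $0$ if $\lambda<\lambda_*$. Comparing with (K2) gives $\lambda_c=\lambda_*$.

Reflection in the diagonal preserves the triangular lattice, so $s(a,b)=s(b,a)$. Two applications of Theorem \ref{column} give, for $L,L+1\in I_\eta$,
\begin{equation}\label{diag}
s(L+1,L+1)-s(L,L)=2\eps L-4\tau_0+o(1)=w+2\eps(L-L_*)+o(1).
\end{equation}
In particular $L\mapsto s(L,L)$ is strictly increasing on $I_\eta$. By \eqref{odds}, its linear interpolation has a zero $L_h=L_*+o(N)$. Summing \eqref{diag} shows that
\[
s(L,L)=(w+o(1))(L-L_h)\qquad\text{whenever }L=L_*+o(N).
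\]

It suffices to prove the theorem along sequences for which $\lambda(L)$ converges. If the limit is $\lambda_c$, take $h=H(L)$, so that $L=L_*+o(N)$. Then
\[
\pi_L(A)=\frac1{1+e^{-s(L,L)}}=\frac1{1+e^{-w(L-L_h)}}+o(1).
\]
Also $\nn\in\{h-1,h\}$ with probability tending to one, by (K1) and Theorem \ref{coarse}. If the limit is larger or smaller than $\lambda_c$, then $L-L_{H(L)}$ tends to $+\infty$ or $-\infty$ respectively, and the claim is (K2). \qed

\section{Surface order estimates for rectangles}\label{surface}

In this section we prove Theorem \ref{coarse}. We assume throughout that $a,b\in I_{2\eta}$. Let $D=(\log N)^2$. A loop is \emph{small} if its length is at most $D$, and \emph{large} otherwise.

\subsection{The wall as an external field}

After summing over multiplicities, $\nu_\cA$ is a hard-core polymer gas with activities $(e^{\beta|\gamma|}-1)^{-1}$, in which incompatible loops intersect. By the theorem of Koteck\'y and Preiss \cite{KP}, for any family $\mathcal B$ of loops,
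\[
\log\nu_\cA(\text{no loop of $\mathcal B$ occurs})=-\sum_X\Phi(X).
\]
The sum is over the clusters $X$ of loops of $\cA$ that contain a loop of $\mathcal B$, and $\Phi$ does not depend on $\cA$. The sum of $|\Phi(X)|$ over the clusters of total length at least $n$ in which some loop encloses a given site is at most $\delta e^{-n}$. The same formula holds for $\hat\pi$, with all loops allowed. We record four consequences.
\begin{enumerate}
\item[(E1)] Adding one edge to $\omega$ multiplies $\hat\pi(E(\omega))$ by a factor in $[e^{-\delta},1]$.
\item[(E2)] If contours $\omega_i$ have total length $O(N)$ and mutual distances at least $2D$, then $\hat\pi(\bigcap_i E(\omega_i))=(1+o(1))\prod_i\hat\pi(E(\omega_i))$.
\item[(E3)] If $\cA$ contains all small loops within distance $5D$ of $x$, then the law of $\psi_x$ under $\nu_\cA$ is within $N^{-10}$, in total variation, of the law of $\phi_0$ under $\hat\pi$.
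\item[(E4)] Let $\gamma$ be a big up loop of length $O(N)$. If $\cA$ consists of small loops and contains all those within distance $5D$ of $\gamma$, then
\[
\nu_\cA(\text{all loops are compatible with }\gamma)=(1+o(1))\,\hat\pi(E(\gamma)).
\]
\end{enumerate}
In (E2)--(E4), the expansions being compared differ only in clusters of length at least $D$. For (E3), apply this to the probability that the loops enclosing $x$ form a given multiset of small loops. For (E4), note that a small loop is incompatible with $\gamma$ exactly when $E(\gamma)$ forbids it.

That the wall acts as a weak field is the key observation of \cite{CLMST14,CLMST}. We need a version for regions of area $N^2$.

\begin{lemma}\label{field}
Let $\cA$ be a finite family of small loops, let $F$ be a set of $O(N^2)$ sites, and let $k:F\to\{h,h+1\}$. Call $x$ \emph{free} if $\cA$ contains all small loops within distance $10D$ of $x$, and let $f$ be the number of sites of $F$ that are not free. Put $\mathcal F=\{\psi_x>-k(x)\text{ for all }x\in F\}$. Then
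\[
\log\nu_\cA(\mathcal F)=-\sum_{x\in F}\rho_{k(x)}+o(N)+O(f/N).
\]
Moreover, if an event $E$ depends only on the loops enclosing sites within distance $2D$ of some site $x$, then $\nu_\cA(E\mid\mathcal F)\le2\sup_{\cA'}\nu_{\cA'}(E)$.
\end{lemma}

\begin{proof}
Fix a site $x$, and let $\Lambda$ be the box of radius $10D$ around it. Let $\mathcal F'$ be the event obtained from $\mathcal F$ by keeping only the constraints at some subset of $F$. Under $\nu_\cA(\cdot\mid\mathcal F')$, reveal every outermost loop whose interior is not contained in $\Lambda$, together with all loops inside it. The revealed loops are at distance at least $9D$ from $x$.

The remaining loops have law $\nu_{\cA'}(\cdot\mid\mathcal F'')$. Here $\cA'\subset\cA$ contains all loops of $\cA$ within distance $8D$ of $x$, and $\mathcal F''$ consists of the constraints of $\mathcal F'$ at the sites of $\Lambda$ not enclosed by a revealed loop. By \eqref{tails},
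\[
\nu_{\cA'}(\mathcal F'')\ge1-O(D^2/N).
\]
This proves the second assertion.

Now let $x\in F$, and suppose that $\mathcal F'$ does not include the constraint at $x$. By \eqref{tails}, the probability $\nu_{\cA'}(\psi_x\le-k(x)\mid\mathcal F'')$ is $O(1/N)$, and it equals
\[
(1+o(1))\,\nu_{\cA'}(\psi_x\le-k(x))+O(D^2e^{-5\beta h}).
\]
If $x$ is free, this is $(1+o(1))\rho_{k(x)}$ by (E3) and the definition of $c_\infty$. After averaging over the revealed loops, the same estimates hold for $\nu_\cA(\psi_x\le-k(x)\mid\mathcal F')$. Imposing the constraints one at a time, and using $\sum_x\rho_{k(x)}=O(N)$, proves the first assertion.
\end{proof}

\subsection{Reduction to one large loop}

We consider surfaces $h-1+\psi$ that are required to be nonnegative on a set $F$, in two settings.
\begin{enumerate}
\item[(I)] $\Gamma$ is an up loop with $\Int\Gamma\subset R$ and $|\Gamma|\le N^{3/2}$. The loops allowed in $\psi$ are those inside $\Gamma$ and compatible with it, and $F=\Int\Gamma$.
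\item[(II)] The loops allowed in $\psi$ are those inside a square of side $100N$ centered at $R$, and $F$ consists of $R$ and its neighbors.
\end{enumerate}
Let $Y(E)$ be the total weight of such surfaces in an event $E$. Let $Y_M$ be the weight of those whose multiset of large loops is exactly $M$. We continue to write $A$ for the event that there is a big up $h$-loop. For an up loop $\gamma$, define
\[
v(\gamma)=q(\gamma)\,e^{\eps|R\cap\Int\gamma|}.
\]

\begin{lemma}\label{one}
\begin{enumerate}
\item[(i)] In setting \textup{(I)}, $Y(A^c)\le e^{o(N)}Y_\emptyset$.
\item[(ii)] In setting \textup{(I)}, let $\gamma$ be a big up loop of length $O(N)$ that lies inside $\Gamma$, at distance at least $10D$ from it. Then $Y_{\{\gamma\}}=e^{o(N)}v(\gamma)Y_\emptyset$.
\item[(iii)] In setting \textup{(II)}, $Y(A)\le e^{o(N)}\big(\sum_\gamma v(\gamma)+e^{-\beta N/2}\big)Y_\emptyset$, where the sum is over the big up loops of length at most $5N$.
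\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi^M=h-1+\sum_{\gamma\in M}\pm\mathbf 1_{\Int\gamma}$, and let $\cA_M$ be the family of allowed small loops compatible with $M$. Then
\begin{equation}\label{ratio}
\frac{Y_M}{Y_\emptyset}=e^{-\beta|M|}\,\nu_{\cA_\emptyset}(\text{all loops are compatible with }M)\;
\frac{\nu_{\cA_M}(\phi^M+\psi\ge0\text{ on }F)}{\nu_{\cA_\emptyset}(h-1+\psi\ge0\text{ on }F)} .
\end{equation}
At most $CD^2(N^{3/2}+|M|)$ sites of $F$ are not free for $\cA_M$.

Apply Lemma \ref{field} to the denominator with $k=h$. Apply it to the numerator with $k=h$ where $\phi^M\le h-1$ and $k=h+1$ where $\phi^M=h$, dropping the constraints where $\phi^M>h$. This only weakens the event in the numerator. So the last fraction in \eqref{ratio} is at most $\exp(G(M)+o(N)+o(1)|M|)$, where
\[
G(M)=\eps\,|R\cap\{\phi^M\ge h\}|+\rho_{h+1}\,|R\cap\{\phi^M>h\}| .
\]
If $M$ is a single up loop, nothing has been weakened and this estimate is an equality. Together with (E4), this proves (ii).

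Big loops are nested and are enclosed only by big loops. Hence $M$ determines whether $A$ holds. If it does, let $\gamma_0$ be the outermost big up $h$-loop. Every site contributes at most $\eps+\rho_{h+1}=\rho_h$ to $G(M)$. Consider a site such that all up loops of $M$ enclosing it are big. It contributes nothing unless it is inside $\gamma_0$, and it contributes more than $\eps$ only if it is also inside a second big up loop.

If $\gamma$ is not big, then
\begin{equation}\label{notbig}
\rho_h|R\cap\Int\gamma|\le(1+\delta)\frac{4\beta}N\cdot\frac{|\gamma|}4\sqrt{|R|/2}\le0.8\beta|\gamma| .
\end{equation}
If $\gamma$ is big, then $|\gamma|\ge2.8N$, so $\rho_{h+1}|R|\le0.8\beta|\gamma|$. Therefore
\[
G(M)\le\eps|R\cap\Int\gamma_0|+0.8\beta\,(|M|-|\gamma_0|),
\]
where the terms involving $\gamma_0$ are omitted on $A^c$.

Each large loop other than $\gamma_0$ thus contributes a factor at most $e^{-\beta|\gamma|/10}$ to our bound on \eqref{ratio}. The sum of the products of these factors over all multisets of allowed large loops is $1+o(1)$. This proves (i).

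For (iii), bound the compatibility probability in \eqref{ratio} by that for $\gamma_0$ alone, and use (E4) if $|\gamma_0|\le5N$. The longer loops $\gamma_0$ contribute at most
\[
O(N^2)\sum_{n>5N}C^ne^{-(\beta-1)n+4.1\beta N}\le e^{-\beta N/2}. \qedhere
\]
\end{proof}

\subsection{Upper bound on the odds}\label{upper}

Identify $R$ with the real rectangle formed by the unit squares centered at its sites. For a convex set $K$, let $P(K)$ be the $\tau$-length of its boundary. Then $|K+rW|=|K|+rP(K)+r^2|W|$, and $P$ is monotone under inclusion. Let
\[
R_0=\{x:x+\eps^{-1}W\subset R\},\qquad K_*=R_0+\eps^{-1}W .
\]
The set $R_0$ is a rectangle with sides $a-2\tau_0/\eps$ and $b-2\tau_0/\eps$. A direct computation gives
\[
\eps|K_*|-P(K_*)=\eps|R_0|-|W|/\eps=\Delta(a,b).
\]
The next lemma follows Santal\'o's proof of Bonnesen's inequality \cite{San}.

\begin{lemma}\label{var}
If $K\subset R$ is convex and $|K|\ge0.4N^2$, then $\eps|K|-P(K)\le\Delta(a,b)$.
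\end{lemma}

\begin{proof}
Let $r=1/\eps$. The set of $x$ for which $x+rW$ meets $K$ has area $|K|+rP(K)+r^2|W|$. By Poincar\'e's formula, the number of intersection points of the two boundaries has integral $4rP(K)$ over $x$. For almost every $x$ at which the boundaries meet, they meet at least twice. So these $x$ have area at most $2rP(K)$.

For the remaining $x$, one body contains the other. Since $r^2|W|\le(1+\delta)N^2/4<|K|$, we must have $x+rW\subset K$, and hence $x\in R_0$. Thus $|K|-rP(K)+r^2|W|\le|R_0|$.
\end{proof}

In setting (II), the values next to $R$ are nonnegative, so the normalized measure $Y$ dominates $\pi_{a,b}$ on $R$. As $A$ is increasing,
\begin{equation}\label{dom}
e^{s(a,b)}\le Y(A)/Y(A^c)\le Y(A)/Y_\emptyset .
\end{equation}
This step removes the lower level lines from the problem. Let $\Sigma$ be the sum of $v(\gamma)$ over all up loops within distance $10N$ of $R$ with $N\le|\gamma|\le5N$. By \eqref{dom} and Lemma \ref{one}(iii), it remains to bound $\Sigma$. By \eqref{notbig}, the loops that are not big contribute at most $e^{-\beta N/10}$ to it.

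We first discard the loops that come back close to themselves. A \emph{chord} of $\gamma$ is a contour with at most $10D$ edges that has its endpoints on $\gamma$ and is otherwise disjoint from it. Call $\gamma$ \emph{regular} if, for each chord, one of the two arcs between its endpoints has length at most $D^2$.

Let $\gamma$ be a big irregular loop counted in $\Sigma$. Take a chord whose shorter arc $\omega$ has $D^2<|\omega|\le2.5N$, and let $\gamma'$ be obtained by replacing $\omega$ with the chord. The loop formed by $\omega$ and the chord encloses at most $(|\omega|+10D)^2/16$ sites. This number is less than $|R|/2$, so $\gamma'$ is an up loop. It is also at most $0.7\beta|\omega|/\eps$. Since $N\le|\gamma|/2\le|\gamma'|\le|\gamma|$, the loop $\gamma'$ is counted in $\Sigma$. By (E1),
\[
v(\gamma)\le v(\gamma')\,e^{-0.3\beta|\omega|+20\beta D}\le v(\gamma')\,e^{-\beta|\omega|/5}.
\]
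Given $\gamma'$, there are at most $O(N)C^n$ choices of $\gamma$ with $|\omega|=n$. So the big irregular loops contribute $o(1)\Sigma$.

Now let $\gamma$ be big and regular. Two of its vertices within distance $2D$ are joined by a contour with at most $10D$ edges, which splits into chords and edges of $\gamma$. They are therefore joined by an arc of length at most $10D^3$.

Cut $\gamma$ at vertices $x_1,\dots,x_j$ into consecutive contours $\omega_i$ with lengths between $\sqrt N$ and $2\sqrt N$. If we delete an initial piece of length $\lceil11D^3\rceil$ from each, the remainders are at mutual distance more than $2D$. By (E1) and (E2),
\[
q(\gamma)\le e^{O(jD^3)}\prod_iq(\omega_i)=e^{o(N)}\prod_iq(\omega_i).
\]
Let $K$ be the intersection of $R$ with the convex hull of the $x_i$. Then
\[
|R\cap\Int\gamma|\le|K|+O(N^{3/2}),\qquad P(K)\le\sum_i\tau(x_{i+1}-x_i).
\]
In particular $|K|\ge0.4N^2$. By \eqref{dks} and Lemma \ref{var}, the sum of $v(\gamma)$ over the big regular loops with given cut points is at most $e^{\Delta(a,b)+o(N)}$. There are $e^{o(N)}$ choices of cut points.

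Altogether, $\Sigma\le e^{\Delta(a,b)+o(N)}+e^{-\beta N/10}+o(1)\Sigma$. In view of \eqref{smallD}, we have proved
\begin{equation}\label{ub}
s(a,b)\le\Delta(a,b)+o(N).
\end{equation}

\subsection{Reduction to good configurations}

Let $\ell=\lfloor2e^{-4\beta}N\rfloor$. Let $R^\circ$ be the set of sites of $R$ that are at distance more than $2\sqrt N$ from its complement and lie outside the four corner squares of side $\ell$. If some up $(h-1)$-loop encloses $R^\circ$, let $\Gamma$ be the outermost one.

Fix $\Gamma$ with $|\Gamma|\le N^{3/2}$ and the values of $\phi$ outside it, and write $\phi=h-1+\psi$ inside. For an edge from a left site $x$ of $\Gamma$ to a right site $y$, we have $|\phi_x-\phi_y|=\psi_x+(h-1-\phi_y)$. The condition that $\psi\ge0$ on the left sites says that all loops of $\psi$ are compatible with $\Gamma$. So, up to a factor that does not depend on $\psi$, the weights are those of setting (I).

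A configuration is \emph{good} if
\begin{enumerate}
\item[(a)] $\Gamma$ exists, $|\Gamma|\le N^{3/2}$, and $\phi\le D$ outside $\Gamma$;
\item[(b)] all loops of $\psi$ are small.
\end{enumerate}
Let $\cG$ be the set of good configurations. Note that $\cG\subset A^c\cap B$.

\begin{lemma}\label{good}
We have $\pi_{a,b}(\nn\ge h-1)\to1$ and
\[
Z_{a,b}(B)=(1+o(1))Z_{a,b}(A^c)=e^{o(N)}Z_{a,b}(\cG).
\]
\end{lemma}

\begin{proof}
We have $H(\ell)=h-1$ and $\lambda(\ell)\to8\beta>\lambda_c$, so (K3) applies to a square of side $\ell$. Place $O(1)$ such squares in $R$ along its four sides, including one in each corner, with consecutive squares shifted by at most $\theta\ell$. They are disjoint from $T\cup T'$.

Given the configuration outside one of these squares, the law inside it dominates a translate of $\pi_\ell$. So with probability $1-o(1)$, even conditionally on $\phi|_{T\cup T'}$, each of their crosses is enclosed by an up $(h-1)$-loop. Consecutive crosses overlap, and the interiors of $(h-1)$-loops are nested or disjoint. Hence one loop encloses all the crosses and the region they surround, and therefore encloses $R^\circ$. This proves the first claim, and shows that $\Gamma$ exists with probability $1-o(1)$ given $B$.

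By \eqref{ub} and \eqref{smallD}, $\pi_{a,b}(A^c)\ge e^{-\kappa N}$. Lemma \ref{test} then shows that $A^c\triangle B$ has probability $o(1)\pi_{a,b}(A^c)$.

Since $B$ is decreasing, FKG gives
\[
\pi_{a,b}(\max\phi>D\mid B)\le\pi_{a,b}(\max\phi>D).
\]
The right side is $o(1)$ by (K1) and comparison with a larger square. The proof of \eqref{crude} shows that an up loop $\gamma$ is an $(h-1)$-loop with probability at most $e^{-\beta|\gamma|+O(N)}$. So $|\Gamma|>N^{3/2}$ has probability at most $e^{-N^{3/2}}$, which is $o(1)\pi_{a,b}(B)$.

Thus the configurations in $A^c$ that satisfy (a) carry a fraction $1-o(1)$ of $Z_{a,b}(A^c)$. For each choice of $\Gamma$ and of the values outside it, Lemma \ref{one}(i) shows that imposing (b) costs a factor $e^{o(N)}$.
\end{proof}

\subsection{Lower bound on the odds}

We first check that $K_*$ avoids the corners of $R$. There are $\binom{2n}n$ monotone contours to $(n,n)$, so (E1) gives $\tau(1,1)\le2\beta-\log4+\delta$. If steps to the right and to the left receive extra factors $e^{\beta-0.1}$ and $e^{-(\beta-0.1)}$, the sum of $e^{-\beta|\omega|}$ over all contours from $0$ still converges. So $\tau_0\ge\beta-0.1$, and hence $2\tau_0-\tau(1,1)\ge1$. It follows that every point of $K_*$ has $\ell^1$-distance at least $1/\eps>2\ell$ from the corners.

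By passing to subsequences, we may assume that $a/N$ and $b/N$ converge, so that $K_*/N$ converges. Fix a small $\xi>0$. Choose a convex polygon $K$ such that $K/N$ is fixed, lies in the interior of the limit of $K_*/N$, and satisfies
\[
\eps|K|-P(K)\ge\Delta(a,b)-\xi N
\]
for large $N$. We may take $|K|\ge0.9N^2$. The polygon is at distance of order $N$ from the complement of $R^\circ$. We now construct loops that follow $\partial K$ counterclockwise.

Let $\zeta>0$ be small, depending on $K$. Shorten each side of $K$ by $\zeta N$ at both ends, and let $x_i,y_i$ be lattice vertices next to the endpoints of the $i$th shortened side. Join $y_i$ to $x_{i+1}$ by a fixed contour $\sigma_i$ of length at most $C\zeta N$ that follows $\partial K$. Surround each segment $[x_i,y_i]$ by a tube whose width is a small constant times $\zeta N$, chosen so that the tubes are at mutual distance of order $N$.

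Let $\omega_i$ range over the contours from $x_i$ to $y_i$ in the $i$th tube with $|\omega_i|\le2|y_i-x_i|_1$. By \eqref{dks}, we can choose $x_i$ and $y_i$ within their unit squares so that
\[
\sum_{\omega_i}q(\omega_i)\ge e^{-\tau(y_i-x_i)-o(N)} .
\]
The length restriction is harmless, since longer contours have total weight at most $Ce^{-2(\beta-C)|y_i-x_i|_1}$.

Let $\omega_i'$ be the part of $\omega_i$ from its last visit to $\sigma_{i-1}$ until its next visit to $\sigma_i$. We have $E(\omega_i)\subset E(\omega_i')$, and the sum of $e^{-\beta|\cdot|}$ over the possibilities for each discarded end is at most $C$. Hence
\[
\sum_{\omega_i'}q(\omega_i')\ge C^{-1}\sum_{\omega_i}q(\omega_i).
\]
Joining the $\omega_i'$ by pieces of the $\sigma_i$ produces a simple big up loop $\gamma$ of length $O(N)$. Each $\gamma$ arises in at most $e^{o(N)}$ ways. By (E1) and (E2),
\[
q(\gamma)\ge e^{-O(\zeta N)}\prod_iq(\omega_i'),\qquad |\Int\gamma|\ge|K|-O(\zeta N^2),
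\]
with constants depending only on $\beta$ and $K/N$. For small $\zeta$, the sum of $v(\gamma)$ over these loops is therefore at least $e^{\Delta(a,b)-2\xi N-o(N)}$.

For each choice of $\Gamma$ and of the values outside it that satisfies (a), apply Lemma \ref{one}(ii) to these loops. The resulting configurations are distinct and belong to $A$. Summing, we obtain
\[
Z_{a,b}(A)\ge e^{\Delta(a,b)-2\xi N-o(N)}Z_{a,b}(\cG).
\]
Since $\xi$ is arbitrary, Lemma \ref{good} and \eqref{ub} give \eqref{odds}.

\subsection{Exchanging the ends of two rectangles}

It remains to prove \eqref{affine}. We exchange two independent surfaces across a path on which they agree, as in disagreement percolation \cite{vdB}. Let $a,b\in I_\eta$, and set
\[
R_1=\{1,\dots,a+m\}\times\{1,\dots,b\},\qquad R_2=\{m+1,\dots,a\}\times\{1,\dots,b\}.
\]
Sample $\phi$ on $R_1$ and $\phi'$ on $R_2$ independently, each conditioned to be good. Let $t=\lceil2\sqrt N\rceil+1$, and let $J$ be the set of sites in $[0.45N,0.55N]\times[t,b+1-t]$. Then $J\subset R_1^\circ\cap R_2^\circ$.

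Given the two loops $\Gamma$ and the values outside them, the fields $\psi$ and $\psi'$ are independent gases of small loops, each conditioned on an event $\mathcal F$ as in Lemma \ref{field}. By the second assertion of that lemma and \eqref{tails}, both $\phi$ and $\phi'$ are at most $D$ everywhere with probability $1-o(1)$.

Call a site \emph{bad} if it is enclosed by a loop of $\psi$ or of $\psi'$. Suppose that a $*$-path of bad sites leads from $x$ to distance $D$. Then the two gases contain a sequence of distinct loops, of total length at least $D$, such that the first encloses $x$ and consecutive interiors intersect or are $*$-adjacent. For two independent unconditioned gases, \eqref{peierls} bounds the probability of this by
\[
e^{-\beta D/2}\sum_{j\ge1}\Big(C\sum_{\gamma:\,0\in\Int\gamma}|\gamma|^2e^{-\beta|\gamma|/2}\Big)^j\le e^{-\beta D/2}.
\]
By Lemma \ref{field}, the conditioning costs at most a factor $4$. A union bound shows that, with probability $1-o(1)$, no bad $*$-path crosses $J$ from left to right. In that case a nearest-neighbor path crosses $J$ from bottom to top with $\phi=\phi'$ along it.

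Consider a pair $(\phi,\phi')$ of good configurations that are bounded by $D$ and have such a path. Take the first bottom-to-top path of $J$ on which $\phi=\phi'$, in some fixed ordering of paths. Extend it vertically to rows $1$ and $b$, and call the result the \emph{cut}. Let $X$ be the set of sites of $\Z\times\{1,\dots,b\}$ that are connected to the far left without meeting the cut. Define
\[
(\chi,\chi')=(\phi,\phi')\text{ on }X,\qquad(\chi,\chi')=(\phi',\phi)\text{ off }X .
\]
Then $\chi$ is a configuration on $\{1,\dots,a\}\times\{1,\dots,b\}$, and $\chi'$ is a configuration on $\{m+1,\dots,a+m\}\times\{1,\dots,b\}$. Both rectangles have size $a\times b$. Each of $\chi,\chi'$ inherits its left test region from one good configuration and its right test region from the other, so each satisfies $B$.

The set on which the two surfaces agree is unchanged. So the cut can be recovered from $(\chi,\chi')$, and the map is injective. The total energy changes only on edges from $x\in X$ to a site $y$ of the cut, and by at most $2|\phi_y-\phi'_y|$ on each such edge. This vanishes except on the two vertical extensions. The change is therefore $O(\sqrt N D)=o(N)$, and
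\[
Z_{a,b}(B)^2\ge e^{-o(N)}Z_{a+m,b}(\cG)\,Z_{a-m,b}(\cG).
\]
By Lemma \ref{good}, this is \eqref{affine}. The proof of Theorem \ref{coarse} is complete. \qed

\end{document}
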